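\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\TV}{d_{\mathsf{TV}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PB}{\mathsf{PB}}
\newcommand{\unif}{\mathsf{Unif}}
\newcommand{\bino}{\mathsf{Binomial}}
\newcommand{\bits}{\mathsf{bits}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Algorithmic Decorrelation and Planted Biclique under Cryptographic Assumptions: The Case of a Logarithmic Side}
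\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the $\sqrt n$ barrier of planted clique problems can be derived from an assumption unrelated to cliques. We consider a biclique $K_{a,b}$ planted in $G(n,1/2)$, with $a=\alpha\log_2 n$ and $b=n^\beta$. Detection is statistically possible when $\alpha+2\beta>1$ and easy when $\beta>1/2$. We show that it is computationally hard whenever $\beta<1/2$ and $\alpha+\beta<1$, assuming subexponential hardness of circular learning with errors, the problem behind fully homomorphic encryption. For every $\alpha\le 1/2$ this determines the phase diagram, which has a polynomially wide statistical-computational gap. We also obtain a narrower gap from learning parity with noise. From sparse XOR we obtain hardness of certifying the absence of balanced bicliques of size $C\log n$, for every $C$. The main reduction first produces tables with dependent noise, and then removes the dependence while preserving the planted signal.
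\end{abstract}

\tableofcontents

\section{Introduction}

In many inference problems, a hidden structure can be found by exhaustive search at signal strengths where no efficient algorithm is known. The standard example is planted clique \cite{Jer,Kuc}. A clique planted in $G(n,1/2)$ is detectable once it has slightly more than $2\log_2 n$ vertices, but known polynomial-time algorithms need order $\sqrt n$ vertices \cite{AKS}. The same barrier appears for planted bicliques. It is supported by two kinds of evidence; see \cite{KM} for a recent account.

The first kind consists of lower bounds for restricted algorithms, such as statistical queries \cite{FGRVX} and sum-of-squares \cite{BHKKMP}. For unbalanced bicliques and general planted subgraphs there are lower bounds against low-degree polynomials \cite{RHS,YZZ,EH}. These results locate the threshold, but each applies to one class of algorithms.

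The second kind consists of average-case reductions, which apply to all efficient algorithms. Planted clique and its bipartite variants are the starting point for many of them \cite{BR,BB}. Such reductions carry the $\sqrt n$ barrier to other problems, but they have to assume it. In cryptography, too, planted clique is treated as a separate assumption \cite{GHJS}.

This leaves open whether the barrier follows from an established cryptographic assumption, such as learning with errors (LWE) \cite{Reg} or learning parity with noise (LPN). These assumptions are known to imply hardness for Gaussian mixtures \cite{BRST,GVV}, and for sparse noisy linear equations and high-order tensor PCA \cite{BBTV}; see also \cite{BH}. To our knowledge, they were not known to imply any statistical-computational gap for a clique or biclique planted in $G(n,1/2)$. In this paper we derive the full $\sqrt n$ threshold, up to a factor $n^{o(1)}$, for bicliques with one side of logarithmic size.

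One step of our approach resembles the work of Bresler, Guo and Polyanskiy \cite{BGP} on random graphs with extra triangles. They showed that a reduction can remove dependence from the noise while keeping a planted signal, and they proved this through \emph{low sensitivity to perturbations}. We need such a step because the noise that comes out of a lattice problem is highly dependent. Like theirs, our reduction reverses a simple forward map. We borrow one of their devices, which is to hide a discrepancy one planted object at a time, through a likelihood ratio equal to a count divided by its mean. Their theorems concern maps between graphs, so we prove the statements that we need.

\subsection{The Problems We Consider}

\paragraph{Hypothesis Testing Setup}
The \emph{advantage} of a test between two distributions is the absolute difference of its acceptance probabilities. A test \emph{solves} the problem if its advantage tends to $1$. Algorithms are randomized and may be non-uniform, so time means circuit size. Logarithms are to base $2$.

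\begin{definition}[Planted Biclique]
To sample from $\PB(n,a,b)$, draw $G(n,1/2)$, choose uniformly random disjoint vertex sets $S$ and $S'$ of sizes $a\ge1$ and $b\ge1$, and add all edges between $S$ and $S'$. The detection problem is to test $G(n,1/2)$ against $\PB(n,a,b)$.
\end{definition}

\paragraph{Circular Learning with Errors}
Let $m$ be a dimension, $q=2^\kappa$ a modulus and $s\in\Z_q^m$ a secret, whose binary digits we list as $\sigma_1,\dots,\sigma_{m\kappa}$. An LWE sample is a vector $(u,\ip us+e)\in\Z_q^{m+1}$, with $u$ uniform and $e$ an independent error. Put $M=(m+1)\kappa$. For $c\in\Z_q^{m+1}$, let $\bits(c)\in\{0,1\}^M$ list its binary digits, and let $\Gamma$ be the matrix of powers of two with $\Gamma\,\bits(c)=c$. A \emph{circular instance} is
\begin{equation}\label{eq:inst}
(A_0,\ A_1+\sigma_1\Gamma,\ \dots,\ A_{m\kappa}+\sigma_{m\kappa}\Gamma),
\end{equation}
where $A_0$ has $M+4m$ columns, the other $A_j$ have $M$ columns, and all columns are independent LWE samples with secret $s$.

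\begin{assumption}[Circular LWE]\label{as:lwe}
There is $\gamma\in(1/2,1)$ for which the following holds. For each $m$ one can choose a power of two $q=m^{O(1)}$, a distribution of secrets, and a distribution of integer errors in $[-B,B]$ with $1\le B\le q/m^4$, so that algorithms of time $2^{m^\gamma}$ distinguish \eqref{eq:inst} from uniform matrices with advantage $o(1)$.
\end{assumption}

\begin{remark}
The instance \eqref{eq:inst} is the Gentry--Sahai--Waters encryption \cite{GSW} of a key under itself. Circular security of this kind is the usual assumption behind bootstrapping in fully homomorphic encryption \cite{Gen,MV}. It is not known to follow from plain LWE. For a uniform secret, $q\approx m^5$ and truncated Gaussian errors of width $\sqrt m$, the best attacks we know of take time $2^{\Theta(m)}$.
\end{remark}

\paragraph{Parity Problems}
Our two secondary results use the following assumptions instead. An LPN sample is $(u,\ip us+e)$ over $\F_2$, where the secret $s\in\F_2^m$ and the vector $u$ are uniform and $e$ is Bernoulli$(\eta)$.

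\begin{assumption}[LPN]\label{as:lpn}
There are $\eta\in(0,1/2)$ and $\gamma\in(1/2,1)$ such that, for large $m$, algorithms of time $2^{m^\gamma}$ distinguish LPN samples from uniform ones with advantage at most $2^{-m^\gamma}$.
\end{assumption}

\begin{assumption}[Sparse XOR]\label{as:xor}
For every $c$ there is $t$ such that the following holds for large $L$. Consider $t$ lists, each of $L$ uniform vectors in $\F_2^{\lfloor\sqrt L\rfloor}$. Algorithms of time $L^c$ have advantage at most $L^{-c}$ in distinguishing them from lists in which $t$ vectors, one at a random position in each list, are conditioned to sum to zero.
\end{assumption}

The best known algorithm for LPN takes time $2^{O(m/\log m)}$ \cite{BKW}. Assumption~\ref{as:xor} is a decision form of learning sparse parities from few examples \cite{KS}.

\subsection{Our Results}

Our main result is the following lower bound.

\begin{theorem}\label{thm:main}
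Suppose Assumption~\ref{as:lwe} holds, and fix $\epsilon>0$. If
\[
b\le n^{1/2-\epsilon}\qquad\text{and}\qquad 2^ab\le n^{1-\epsilon},
\]
then every polynomial-time test between $G(n,1/2)$ and $\PB(n,a,b)$ has advantage $o(1)$.
\end{theorem}

It should be compared with the following routine facts, proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:stat}
Let $a\le\log n$ and $b\le n/4$.
\begin{enumerate}
\item If $2^ab^2=o(n)$, every test has advantage $o(1)$.
\item If $2^ab^2\ge n\log^3n$ and $b\ge\log^3n$, exhaustive search solves detection.
\item If $b\ge10\sqrt{n\log n}$, the maximum degree solves detection.
\end{enumerate}
\end{proposition}

\begin{corollary}[Phase Diagram]
Suppose Assumption~\ref{as:lwe} holds. Let $a=\lfloor\alpha\log n\rfloor$ and $b=\lfloor n^\beta\rfloor$, with $0<\alpha\le1/2$ and $0<\beta<1$. Detection is
\[
\text{impossible if }\beta<\tfrac{1-\alpha}2,\qquad
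\text{possible but hard if }\tfrac{1-\alpha}2<\beta<\tfrac12,\qquad
\text{easy if }\beta>\tfrac12.
\]
\end{corollary}

For example, when $a=\lfloor\frac12\log n\rfloor$ the statistical threshold is $b=n^{1/4+o(1)}$ and the computational threshold is $b=n^{1/2+o(1)}$. In the hard phase it is also hard to recover $S$, because the test in Part 2 can be applied to a single candidate set in polynomial time.

\paragraph{A Gap without Circular Security}
Plain LPN gives a narrower gap, which still exceeds every power of $\log n$.

\begin{theorem}\label{thm:lpn}
Suppose Assumption~\ref{as:lpn} holds. Fix $0<\alpha<1$ and $0<\delta<1-\frac1{2\gamma}$. If $a=\lfloor\alpha\log n\rfloor$ and $b\le2^{(\log n)^\delta}\sqrt{n/2^a}$, then every polynomial-time test between $G(n,1/2)$ and $\PB(n,a,b)$ has advantage $o(1)$.
\end{theorem}

\paragraph{Balanced Bicliques}
With high probability $G(n,1/2)$ has no $K_{k,k}$ with $k\ge2\log n$. We show that this cannot be certified even up to a constant factor.

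\begin{theorem}\label{thm:cert}
Suppose Assumption~\ref{as:xor} holds. Fix $C\ge1$ and let $k=\lceil C\log n\rceil$. A polynomial-time algorithm that rejects every graph containing $K_{k,k}$ accepts $G(n,1/2)$ with probability $o(1)$.
\end{theorem}

\begin{remark}
We do not derive the planted clique conjecture itself. In the range of Theorem~\ref{thm:main}, $G(n,1/2)$ already contains copies of $K_{a,b}$, and the signal is the excess of common neighbors of $S$. Theorem~\ref{thm:cert} concerns bicliques that are absent from $G(n,1/2)$, but it is about certification only. Detection with $2^ab>n$ remains open under these assumptions.
\end{remark}

\section{General Result and Application to Planted Biclique}

We first show that a supply of hidden parities can be turned into a planted biclique. We then state two lemmas that provide the supply, deduce Theorems~\ref{thm:main} and~\ref{thm:lpn}, and describe the ideas behind the harder lemma.

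\subsection{Reductions from Parity Sources}

\begin{definition}[Parity Source]
Let $V$ be a finite set, $\cJ$ a family of nonempty subsets of $[K]$, and $\theta\in(0,1]$. A \emph{source} answers each request $J\in\cJ$ with a fresh tuple of tables $g=(g_i)_{i\in J}$, where $g_i:V\to\{\pm1\}$. The \emph{null source} returns uniform tables. The \emph{planted source} with secret $z\in V^K$ returns tables whose density with respect to the uniform law is
\[
1+\theta^{|J|}\prod_{i\in J}g_i(z_i).
\]
\end{definition}

\begin{theorem}\label{thm:general}
Let $\tau:[a]\to[K]$, and let $D$ be the number of nonempty $T\subseteq[a]$ with $\tau(T)\notin\cJ$. Suppose that $a|V|\le n/2$ and $2^{a+1}b\le\theta^Kn$. There is an algorithm of time $n^{O(1)}$ that makes at most $n$ requests and outputs a graph $G$ with the following properties.
\begin{enumerate}
\item For the null source, $G\sim G(n,1/2)$.
\item For the planted source with any secret $z$,
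\[
\TV\big(G,\PB(n,a,b)\big)\le b\sqrt{2D/n}+3\sqrt{2^ab/n}.
\]
\end{enumerate}
\end{theorem}

The proof expands the law of a planted column in parities. Such expansions are a familiar link between noisy parities and learning problems \cite{KKMS,FGKP}, including learning junta distributions \cite{Ber}. Here we must reproduce one specific distribution although some of its parities are unavailable.

\subsubsection{The Reverse Map}

Take $[a]\times V$ as the set of \emph{rows}, and take $N=n-a|V|\ge n/2$ further vertices as \emph{columns}. A column is described by $x\in\{\pm1\}^{[a]\times V}$, where $+1$ denotes an edge. For nonempty $T\subseteq[a]$, the \emph{forward map} $\Phi_T$ sends $x$ to the tables
\[
g_i(v)=\prod_{j\in T:\ \tau(j)=i}x_{j,v},\qquad i\in\tau(T),\ v\in V.
\]
It is a surjective group homomorphism, so it preserves the uniform law. Its time reversal draws a uniform element of $\Phi_T^{-1}(g)$. This is efficient, because the products involve disjoint sets of entries.

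Let $\rho=b/N$. Each column is generated independently as follows.
\begin{enumerate}
\item Select at most one set $T$, where each $T$ with $\tau(T)\in\cJ$ has probability $\rho\,\theta^{-|\tau(T)|}$.
\item If no set was selected, draw $x$ uniformly. Otherwise request $\tau(T)$, receive $g$, and draw $x$ uniformly from $\Phi_T^{-1}(g)$.
\end{enumerate}
Step 1 is well defined because $2^a\rho\,\theta^{-K}\le1$, which also gives $\rho\le1/2$. It is efficient because $2^a\le n$. Finally, decide all pairs of rows and all pairs of columns by fair coins, and permute the $n$ vertices uniformly.

\subsubsection{Proof of Theorem~\ref{thm:general} via Single Column Lemma}

Fix a set $S$ of $a$ rows. To \emph{plant} a column is to set its entries on $S$ to $+1$. Let $P_k$ be the law of $N$ uniform columns after a uniformly random set of $k$ of them has been planted.

\begin{lemma}[Single Column Lemma]\label{lem:column}
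For $0\le k<N$, we have $\TV(P_k,P_{k+1})\le\frac12\sqrt{2^a/(N-k)}$.
\end{lemma}

\begin{proof}
Plant the columns one at a time, and condition on the positions of the first $k$. Among the other $N-k$ columns, let $Z$ count those equal to $+1$ on $S$. Planting one more has likelihood ratio $Z/\E Z$, where $Z\sim\bino(N-k,2^{-a})$. The claim follows from Lemma~\ref{lem:count} and convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For the null source all columns are uniform, which gives Part 1.

For the planted source, let $S=\{(j,z_{\tau(j)}):j\in[a]\}$ and $\chi_T(x)=\prod_{j\in T}x_{j,z_{\tau(j)}}$. If $g=\Phi_T(x)$, then $\prod_{i\in\tau(T)}g_i(z_i)=\chi_T(x)$. Given $T$, a column therefore has density $1+\theta^{|\tau(T)|}\chi_T$. Averaging over $T$, its density is
\[
p'=1+\rho\sum_{T:\ \tau(T)\in\cJ}\chi_T.
\]
A uniform column that is planted with probability $\rho$ has density
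\[
p=1-\rho+\rho\,2^a\mathbf 1\{x=+1\text{ on }S\}=1+\rho\sum_{T\ne\emptyset}\chi_T.
\]
Since $p\ge1/2$ and the $\chi_T$ are orthonormal,
\[
\mathsf{KL}(p'\|p)\le\E_{x\sim\unif}\frac{(p'(x)-p(x))^2}{p(x)}\le2\rho^2D.
\]
By Pinsker's inequality, replacing $p'$ by $p$ in all $N$ columns costs at most $\sqrt{N\rho^2D}\le b\sqrt{2D/n}$ in total variation.

The resulting law is the mixture of $P_k$ over $k\sim\bino(N,\rho)$. We have $b\le N/2$. For $k\le N/2$, Lemma~\ref{lem:column} and the triangle inequality give $\TV(P_k,P_b)\le|k-b|\sqrt{2^a/n}$. Moreover $\E|k-b|\le\sqrt b$, and Markov's inequality gives $\Pr(k>N/2)\le4b/n\le2\sqrt{2^ab/n}$. So the mixture is within $3\sqrt{2^ab/n}$ of $P_b$. The last step of the algorithm maps $P_b$ exactly to $\PB(n,a,b)$.
\end{proof}

\subsection{Applying Theorem~\ref{thm:general} to Circular LWE}

The next lemma is the main technical step. It is proved in Section~\ref{sec:lwe}.

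\begin{lemma}[Parity Source from Circular LWE]\label{lem:lwe}
Take the parameters of Assumption~\ref{as:lwe}, with $m$ large, and set
\[
K=\lfloor\sqrt m\rfloor,\quad t=\lceil K/\log m\rceil,\quad d=\lceil2m/t\rceil,\quad V=\Z_q^d,\quad\cJ=\{J\subseteq[K]:|J|\ge t\}.
\]
There are $\theta\ge1/(4K)$ and an algorithm that, given an instance, answers any $Q$ requests in time $Q(|V|m)^{O(1)}$. Up to total variation $O((Qm+2^K)2^{-m})$, its answers are those of the null source if the instance is uniform, and those of a planted source with a random secret if the instance is circular.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\lambda$ with $1/\gamma<\lambda<2$, and let $m=\lceil(\log n)^\lambda\rceil$. Since $\lambda<2$,
\[
\log|V|=O(\sqrt m\log^2m)=o(\log n)\qquad\text{and}\qquad\theta^K\ge(4K)^{-K}=n^{-o(1)}.
\]
Also $a\le\log n$, so the hypotheses of Theorem~\ref{thm:general} hold for large $n$.

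Choose $\tau$ with fibers of size at most $\lceil a/K\rceil$. A set $T$ with $|\tau(T)|<t$ is determined by $\tau(T)$ and a subset of its preimage. Hence
\[
D\le2^K\,2^{t\lceil a/K\rceil}=n^{o(1)}.
\]
The error in Theorem~\ref{thm:general} is thus at most $n^{-\epsilon/2+o(1)}$. The error in Lemma~\ref{lem:lwe} with $Q=n$ is $o(1)$, because $\lambda>1$.

A polynomial-time test for the biclique therefore yields a test for circular LWE with the same advantage, up to $o(1)$. Its time is $n^{O(1)}$, which is at most $2^{m^\gamma}$ for large $n$ because $\lambda\gamma>1$. By Assumption~\ref{as:lwe} the advantage is $o(1)$.
\end{proof}

\subsection{Applying Theorem~\ref{thm:general} to LPN}

From LPN we can answer only the request $J=[K]$. The following lemma is proved in Section~\ref{sec:lpn}.

\begin{lemma}[Parity Source from LPN]\label{lem:lpn}
Suppose Assumption~\ref{as:lpn} holds. Let $m=\lceil(\log n)^\lambda\rceil$ with $1/\gamma<\lambda<2$, and set
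\[
K=\lfloor\sqrt m\rfloor,\qquad|V|=2^{\lceil2m/K\rceil},\qquad\cJ=\{[K]\},\qquad\theta=1-2\eta.
\]
Given $n$ answers, algorithms of time $n^{O(1)}$ distinguish the null source from the planted source with a uniform secret with advantage $o(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lpn}]
Choose $\lambda$ with $1/\gamma<\lambda<2(1-\delta)$. Then $|V|=n^{o(1)}$, $\theta^K=n^{-o(1)}$ and $2^ab\le n^{(1+\alpha)/2+o(1)}$, so Theorem~\ref{thm:general} applies and its second error term is $o(1)$. Choose $\tau$ with fibers of size at least $\lfloor a/K\rfloor$. A set counted by $D$ misses a whole fiber, so $D\le K2^{a-\lfloor a/K\rfloor}$. Therefore
\[
b^2D/n\le K\,2^{2(\log n)^\delta-\lfloor a/K\rfloor}=o(1),
\]
since $a/K=\Theta((\log n)^{1-\lambda/2})$ and $1-\lambda/2>\delta$. Lemma~\ref{lem:lpn} completes the proof.
\end{proof}

\subsection{Removing the Dependence: Main Ideas Behind Lemma~\ref{lem:lwe}}

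To reach $b=n^{1/2-\epsilon}$, we need parities on all large sets $J$, with one common secret. We therefore encode $s$ linearly as $z=(z_1,\dots,z_K)$, so that any $t$ blocks determine $s$. An LWE sample then becomes a noisy linear equation in the blocks of any $J$ we choose. This is the idea behind Pietrzak's subspace LWE \cite{Pie}.

The tables obtained in this way are linear functions on $V$, so their entries are strongly dependent. We mask them with uniformly random tables $f_i$. To keep the equation valid, we must add $\sum_if_i(z_i)$ to its right side without knowing $z$. The circular instance lets us do so homomorphically.

This moves the dependence into the error term, which now depends on the masks. A small amount of extra noise makes the error only weakly sensitive to them. Summing independent copies then turns low sensitivity into independence, up to an exponentially small error. The planted equation survives because it is linear in the masks.

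\section{Preliminaries}

We identify a random variable with its law inside $\TV$, and freely use convexity and the data processing inequality. We ignore the exponentially small errors of sampling with fair bits.

\begin{lemma}\label{lem:count}
If $dP'/dP=Z/\E_PZ$ and $\mathrm{Var}_P(Z)\le\E_PZ$, then $\TV(P,P')\le\frac12(\E_PZ)^{-1/2}$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz to $\TV(P,P')=\frac12\E_P|Z/\E_PZ-1|$.
\end{proof}

The next statement is the leftover hash lemma \cite{ILL}. It holds for every modulus, because the difference of two distinct binary vectors has an entry $\pm1$.

\begin{lemma}\label{lem:lhl}
If $A\in\Z_q^{k\times\ell}$ and $r\in\{0,1\}^\ell$ are uniform, then
$\E_A\,\TV(Ar,\unif)\le\frac12\sqrt{q^k/2^\ell}$,
where the distance is computed for fixed $A$.
\end{lemma}

Our decorrelation step is a product argument of the kind used in indistinguishability amplification \cite{MPR}. Its role is close to that of ciphertext sanitization \cite{DS}.

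\begin{lemma}[Decorrelation from Low Sensitivity]\label{lem:decor}
Let $H$ be a finite abelian group and let $(\xi,e)$ be a random element of $H\times\Z$ with $|e|\le W$. Suppose that $\TV(\xi,\unif(H))\le\delta$, and that any two conditional laws of $e$ given $\xi$ are within total variation $\epsilon$. Then the sum of $R$ independent copies of $(\xi,e)$ is within total variation $R\delta+(2\epsilon)^R$ of $\unif(H)\times\nu'$, for some law $\nu'$ on $[-RW,RW]$.
\end{lemma}

\begin{proof}
Let $\nu_x$ be the law of $e$ given $\xi=x$. For $x$ outside the support of $\xi$, let $\nu_x$ be any one of these laws. Put $\mu(x,y)=\nu_x(y)/|H|$. This is within $\delta$ of the law of $(\xi,e)$, so replacing all $R$ copies by $\mu$ costs $R\delta$.

Let $\nu$ be the average of the $\nu_x$, and write $\mu=\unif(H)\times\nu+\Delta$. Then $\|\Delta\|_1\le2\epsilon$, and $\sum_x\Delta(x,y)=0$ for each $y$. The second property gives $(\unif(H)\times\nu)*\Delta=0$. All cross terms in the $R$-fold convolution therefore vanish:
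\[
\mu^{*R}=\unif(H)\times\nu^{*R}+\Delta^{*R}.
\]
Finally, $\|\Delta^{*R}\|_1\le(2\epsilon)^R$.
\end{proof}

\section{Decorrelation Preserves the Planted Parity}\label{sec:lwe}

This section proves Lemma~\ref{lem:lwe}. Write the instance as $(A_0,C_1,\dots,C_{m\kappa})$. Tables take values in $\F_2$, and are converted to signs by $x\mapsto(-1)^x$ at the end. In the circular case, the \emph{phase} of $c=(u,w)\in\Z_q^m\times\Z_q$ is
\[
\varphi(c)=w-\ip us.
\]
It is linear in $c$, and the phase of an LWE sample is its error. Phases appear only in the analysis.

\subsection{Step 1: Encoding the Secret}

Draw uniform matrices $R_1,\dots,R_K\in\Z_q^{d\times m}$ once, to be used for all requests. In the circular case, the secret of the source will be $z_i=R_is$. We need two events.

\begin{itemize}
\item[\textbf{E1}] For every $J\in\cJ$, the map $(y_i)_{i\in J}\mapsto\sum_{i\in J}R_i^\top y_i$ has rank $m$ modulo $2$.
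\item[\textbf{E2}] For uniform $r\in\{0,1\}^{M+4m}$, the vector $A_0r$ is within $2^{-m}$ of uniform. In the circular case we require this only of its first $m$ coordinates.
\end{itemize}

For a fixed $J$, the rank condition fails with probability at most $2^{m-td}\le2^{-m}$. So E1 fails with probability at most $2^{K-m}$. By Lemma~\ref{lem:lhl} and Markov's inequality, E2 fails with probability at most $2^{-m}$.

Under E1 each map has an $m\times m$ minor of odd determinant, which is invertible modulo $q$. For any $u$ we can therefore solve $\sum_{i\in J}R_i^\top y_i=u$ efficiently, and then
\begin{equation}\label{eq:split}
\ip us=\sum_{i\in J}\ip{y_i}{z_i}.
\end{equation}

From now on fix the instance, its secret and errors if it is circular, and the $R_i$, so that E1 and E2 hold. Each request is answered with fresh randomness. It suffices to answer one request $J$ with error $O(m2^{-m})$.

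\subsection{Step 2: Evaluating a Table at the Secret}

We use the standard homomorphic selection and table lookup \cite{GSW,AP,CGGI}. For $c_0,c_1\in\Z_q^{m+1}$, define
\[
\mathsf{Sel}_j(c_0,c_1)=c_0+C_j\,\bits(c_1-c_0).
\]
In the circular case this equals $c_{\sigma_j}+A_j\,\bits(c_1-c_0)$. Its phase is therefore $\varphi(c_{\sigma_j})$ plus an integer of absolute value at most $MB$.

Fix $i\in J$ and a table $f_i:V\to\F_2$. From $R_i$ we can compute $p_1,\dots,p_{m\kappa}\in V$ such that $z_i=\sum_j\sigma_jp_j$; each $p_j$ is a power of two times a column of $R_i$. For all $v\in V$ and $1\le j\le m\kappa$, compute
\[
c^{(0)}(v)=\big(0,\tfrac q2f_i(v)\big),\qquad
c^{(j)}(v)=\mathsf{Sel}_j\big(c^{(j-1)}(v),\,c^{(j-1)}(v+p_j)\big).
\]
By induction, the phase of $c^{(j)}(v)$ is $\frac q2f_i(v+\sum_{l\le j}\sigma_lp_l)$, up to an error of at most $jMB$.

For $f=(f_i)_{i\in J}$, let $\mathsf{Eval}(f)$ be the sum over $i\in J$ of the vectors $c^{(m\kappa)}(0)$. Its phase is $\frac q2F(f)$, up to an error of at most $Km\kappa MB$, where
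\[
F(f)=\sum_{i\in J}f_i(z_i)\in\F_2.
\]

\subsection{Step 3: Decorrelating the Error}

Let $B_0=\lceil(Km\kappa M+M+4m)B\rceil$. Draw uniform tables $f'$, a uniform binary vector $r$, and a uniform integer $\omega\in[-4B_0,4B_0]$. Form
\[
c'=\mathsf{Eval}(f')+A_0r+(0,\omega).
\]
Repeat this $m$ times independently. Let $f$ be the sum of the $m$ tuples $f'$, and let $(u,w)$ be the sum of the $m$ vectors $c'$.

\begin{lemma}\label{lem:ideal}
The triple $(f,u,w)$ is within total variation $(m+1)2^{-m}$ of the following ideal law. The pair $(f,u)$ is uniform. In the uniform case, $w$ is uniform and independent of $(f,u)$. In the circular case,
\[
w=\ip us+\tfrac q2F(f)+e,
\]
where $e$ is independent of $(f,u)$ and $|e|<q/8$.
\end{lemma}

\begin{proof}
In the uniform case, one term $A_0r$ is independent of $f$ and of all other terms, and E2 gives the claim.

In the circular case, write
\[
c'=\big(u',\ \ip{u'}s+\tfrac q2F(f')+e'\big),\qquad e'=e_0(f',r)+\omega,\qquad|e_0(f',r)|\le B_0.
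\]
By E2, the pair $\xi=(f',u')$ is within $2^{-m}$ of uniform on the group $\F_2^{J\times V}\times\Z_q^m$. It is a function of $(f',r)$, and $\omega$ is independent of $(f',r)$. So each conditional law of $e'$ given $\xi$ is a mixture of shifts of the law of $\omega$, each by at most $B_0$. Any two such laws are within total variation $2B_0/(8B_0+1)\le1/4$.

Apply Lemma~\ref{lem:decor} with $R=m$, $\delta=2^{-m}$, $\epsilon=1/4$ and $W=5B_0$. Since $F$ is linear, the formula for $c'$ is preserved by summation. Finally,
\[
|e|\le5mB_0=O(m^{3.5}\log^2m)\,B<q/8
\]
for large $m$, because $q\ge m^4B$.
\end{proof}

\subsection{Step 4: Rounding to Bits}

It remains to turn an approximate equation modulo $q$ into a parity with an exactly known bias. We round the summands separately, as is done for two parties in \cite{DHRW}, and we erase those whose rounding could cause a carry.

Let $\Lambda\subseteq\Z_q$ consist of the residues of the integers of absolute value at most $q/(8K)$. Call an element \emph{roundable} if it lies in $\Lambda$ or in $\Lambda+q/2$, and let its \emph{bit} be $0$ or $1$ respectively. The fraction of roundable elements is
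\[
\theta=2|\Lambda|/q\ge1/(4K).
\]
Given $(f,u,w)$, the algorithm proceeds as follows.
\begin{enumerate}
\item Solve $\sum_{i\in J}R_i^\top y_i=u$ by a fixed rule. Draw independent uniform $o_i\in\Z_q$, and put $h_i(v)=\ip{y_i}v+o_i$.
\item If $h_i(v)$ is roundable, let $g_i(v)$ be $f_i(v)$ plus the bit of $h_i(v)$. Otherwise let $g_i(v)$ be a fresh uniform bit.
\item Let $\ell=0$ if $w+\sum_io_i$ lies in $[-q/4,q/4)$ modulo $q$, and let $\ell=1$ otherwise.
\item Add $\ell$ to every entry of the table $g_{\min J}$, and output the tables.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:lwe}]
The running time is as claimed. By Lemma~\ref{lem:ideal}, it suffices to show that the output is exactly right under the ideal law. Let $g$ denote the tables before the last operation. Since $f$ is uniform and independent of $(u,o)$, the tuple $g$ is uniform given $(u,o)$.

In the uniform case $\ell$ is independent of $g$, so the output is uniform.

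In the circular case, condition on $(u,o,e)$. The tuples $f$ and $g$ are each still uniform, and \eqref{eq:split} gives
\begin{equation}\label{eq:sum}
w+\sum_{i\in J}o_i=\sum_{i\in J}\Big(h_i(z_i)+\tfrac q2f_i(z_i)\Big)+e.
\end{equation}
The values $h_i(z_i)$ are independent and uniform over the choice of $o$, so they are all roundable with probability $\theta^{|J|}$.

Suppose they are all roundable. Then \eqref{eq:sum} differs from $\frac q2\sum_ig_i(z_i)$ by at most $q/8+|e|<q/4$, so $\ell=\sum_ig_i(z_i)$. The last operation is then a linear projection onto the hyperplane $\{\sum_ig_i(z_i)=0\}$, and the output is uniform on that hyperplane.

Suppose instead that some $h_i(z_i)$ is not roundable. Flipping $f_i(z_i)$ leaves $g$ unchanged. It also shifts \eqref{eq:sum} by $q/2$, which flips $\ell$. Thus $\ell$ is uniform and independent of $g$, and the output is uniform.

In sign notation, the mixture of these two cases has density $1+\theta^{|J|}\prod_{i\in J}g_i(z_i)$, as required.
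\end{proof}

\section{Hidden Parities from LPN}\label{sec:lpn}

The argument below adapts the lossy-matrix method of \cite{GKPV}; see also \cite{YZ,GVV}. A noisy matrix of low rank is pseudorandom, and it already contains short linear relations among its rows.

\begin{proof}[Proof of Lemma~\ref{lem:lpn}]
We again use $\F_2$-valued tables. Consider four ways of producing $n$ answers.
\begin{itemize}
\item[$H_0$:] All tables are uniform.
\item[$H_1$:] Draw uniform labels $w_{i,v}\in\F_2^m$ once. For each answer, draw a fresh uniform $x\in\F_2^m$, and let $g_i(v)$ be $\ip x{w_{i,v}}$ plus independent Bernoulli$(\eta)$ noise.
\item[$H_2$:] As in $H_1$, but first draw a uniform $z\in V^K$ and condition the labels on $\sum_iw_{i,z_i}=0$.
\item[$H_3$:] As in $H_2$, but replace every entry $g_i(v)$ with $v\ne z_i$ by a uniform bit.
\end{itemize}

\paragraph{From $H_0$ to $H_1$}
Change one answer at a time. Use the vectors of an LPN challenge as the labels, and its bits as the answer being changed. The other answers can be generated from the labels. The total advantage is at most $n2^{-m^\gamma}=o(1)$.

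\paragraph{From $H_1$ to $H_2$}
The likelihood ratio of the labels is $Z/\E Z$, where $Z$ counts the tuples $z$ with $\sum_iw_{i,z_i}=0$. For uniform labels these events are pairwise independent, and $\E Z=|V|^K2^{-m}\ge2^m$. By Lemma~\ref{lem:count}, the distance is at most $2^{-m/2}$.

\paragraph{From $H_2$ to $H_3$}
Fix $z$ and the $K$ labels $w_{i,z_i}$. Choose $P\in\F_2^{m\times(m-K)}$ of full column rank whose columns are orthogonal to these labels. Take an LPN challenge in dimension $m-K$, with one sample $(u_{i,v},\ell_{i,v})$ for each $v\ne z_i$. Draw $w_{i,v}$ uniformly subject to $P^\top w_{i,v}=u_{i,v}$; these labels are uniform.

For the answer being changed, draw a uniform $x_0$. Set $g_i(v)=\ip{x_0}{w_{i,v}}+\ell_{i,v}$ for $v\ne z_i$, and let $g_i(z_i)$ be $\ip{x_0}{w_{i,z_i}}$ plus noise. If the challenge has secret $y$, this is an answer of $H_2$ with $x=x_0+Py$. If the challenge is uniform, it is an answer of $H_3$. The total advantage is at most $n2^{-(m-K)^\gamma}=o(1)$.

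\paragraph{Identifying $H_3$}
Except with probability at most $2^{K-m}$, the labels $w_{i,z_i}$ have rank $K-1$. In that case $(\ip x{w_{i,z_i}})_i$ is uniform on the vectors of even weight. In sign notation it has density $1+\prod_ig_i(z_i)$, and the noise multiplies the second term by $\theta^K$. So $H_3$ is within $o(1)$ of the planted source.
\end{proof}

\section{Certifying the Absence of Balanced Bicliques}

We prove Theorem~\ref{thm:cert} by hiding vertices whose neighborhoods have low rank. For a linear code $\cC\subseteq\F_2^w$, let $X(\cC,L,d)$ consist of $w$ lists of $L$ vectors in $\F_2^d$. One uniformly random position in each list is special. The $w$ special vectors form a $w\times d$ matrix whose columns are independent uniform codewords, and all other vectors are uniform.

Let $\cP$ be the even-weight code of length $t$. Assumption~\ref{as:xor} concerns $X(\cP,L,\lfloor\sqrt L\rfloor)$. The tensor power $\cP^{\otimes j}$ has length $t^j$ and dimension $(t-1)^j$, so its rate tends to zero as $j$ grows.

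\begin{lemma}[Composition]\label{lem:comp}
Fix $c\ge6$, the corresponding $t$ from Assumption~\ref{as:xor}, and $j\ge1$. For $d\le\sqrt L/t^j$, algorithms of time $O(L^{c-1})$ distinguish $X(\cP^{\otimes j},jL,d)$ from uniform lists with advantage $O(L^{1-c})$.
\end{lemma}

\begin{proof}
The case $j=1$ follows by deleting coordinates. To pass from $j$ to $j+1$, let $d\le\sqrt L/t^{j+1}$ and start with $t^j$ lists of $jL$ vectors of dimension $(t-1)d$. Replace each list by $t$ new lists as follows. Cut each vector into $t-1$ vectors of dimension $d$, append their sum, and put the $i$th of these $t$ vectors in the $i$th new list. Then add $L$ fresh uniform vectors to every new list, and shuffle the lists independently.

A uniform input vector becomes a uniform $t$-tuple with sum zero, which we call a \emph{decoy}. Each coordinate of the special vectors becomes a uniform codeword of $\cP^{\otimes(j+1)}$, independently.

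A decoy, together with $L-1$ of the fresh vectors from each of its $t$ lists, is a copy of $X(\cP,L,d)$ up to order. It is independent of all other vectors. So we can replace the $O(L)$ decoys by uniform tuples, one at a time, at a cost of $L^{-c}$ each. After this replacement, a uniform input gives uniform lists, and the input $X(\cP^{\otimes j},jL,(t-1)d)$ gives $X(\cP^{\otimes(j+1)},(j+1)L,d)$. The claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Suppose the algorithm has time $n^{c_0}$. Set $L=\lfloor\sqrt n\rfloor$ and $c=2c_0+6$, and take the corresponding $t$. Choose $j$ with $(1-1/t)^j\le1/(20C)$. Put $d=\lfloor\sqrt L/t^j\rfloor$ and $h=\lceil k/t^j\rceil$.

Take $h$ independent copies of $X(\cP^{\otimes j},jL,d)$. Create a vertex for each vector and for each of the $d$ coordinates, which gives $o(n)$ vertices. Join a vector to a coordinate when its entry there is zero. Add vertices until there are $n$, and decide all other pairs by fair coins. Uniform lists would give exactly $G(n,1/2)$. By Lemma~\ref{lem:comp}, the algorithm's acceptance probabilities on our graph and on $G(n,1/2)$ differ by $O(hL^{1-c})=o(1)$.

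There are $ht^j\ge k$ special vectors. Each coordinate vanishes on all of them independently, with probability $2^{-h(t-1)^j}$, which is at least $n^{-1/10}$ for large $n$. Since $d=\Theta(n^{1/4})$, at least $k$ coordinates do so with high probability. The graph then contains $K_{k,k}$ and is rejected.
\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:stat}]
\emph{Part 1.} Reveal $S$ and regard the other $n-a$ vertices as columns. By Lemma~\ref{lem:column}, the total variation distance is at most $\frac b2\sqrt{2^a/(n-a-b)}=o(1)$.

\emph{Part 2.} Let $\mu=(n-a)2^{-a}$. Declare the graph planted if some set of $a$ vertices has at least $\mu+b/4$ common neighbors. Under $G(n,1/2)$, Bernstein's inequality bounds the probability of this for a fixed set by
\[
\exp\big(-\Omega(\min\{b^2/\mu,\,b\})\big)=\exp(-\Omega(\log^3n)),
\]
and there are at most $2^{\log^2n}$ sets. Under $\PB(n,a,b)$, the number of common neighbors of $S$ is $b+\bino(n-a-b,2^{-a})$. It has mean at least $\mu+b/2$ and variance at most $\mu=o(b^2)$. By Chebyshev's inequality it exceeds the threshold with high probability.

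\emph{Part 3.} By Hoeffding's inequality, with high probability all degrees in $G(n,1/2)$ are at most $(n-1)/2+\sqrt{n\log n}$. Under $\PB(n,a,b)$, the degree of a vertex of $S$ has mean $(n-1)/2+b/2$ and variance at most $n$, so it exceeds this value with high probability.
\end{proof}

\end{document}
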